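\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\partial}
\newcommand{\Lb}{\underline L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\jr}{\langle r\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[The slightly supercritical blow-up threshold]{On the blow-up threshold for the slightly supercritical focusing wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\pr_{tt}u-\Delta u=|u|^{p-1}u$ in $\R^3$ with $p=5$, the stable manifold of the ground state separates scattering from blow-up. For $p>5$ the solutions at the threshold are conjectured to be asymptotically self-similar. We prove this for all radial data in an arbitrarily large ball, provided $p-5$ is small in terms of its radius. Every global solution scatters, and every threshold solution blows up in finite time with one of finitely many self-similar profiles. Near the Krieger--Schlag manifold and its large data continuation the profile is unique.
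\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq:nlw}
\pr_{tt}u-\Delta u=|u|^{p-1}u,\qquad (u,\pr_tu)(0)=f=(f_1,f_2)
\end{equation}
in $\R^3$, with real radial data and $p\ge5$. Small data scatter, and compactly supported data of negative energy blow up~\cite{Lev}. We want to know what happens in between. For $p=5$ there is the static solution $W=(1+r^2/3)^{-1/2}$. Krieger and Schlag~\cite{KS} constructed a hypersurface of data near $W$ whose evolution converges to a rescaled $W$ plus radiation. It separates scattering from blow-up~\cite{KNS1}.

For $p>5$ there is no nonzero static solution of finite energy. Put
\[
\alpha=\frac2{p-1},\qquad m=1-\alpha,\qquad \theta=1-2\alpha=\frac{p-5}{p-1}.
\]
The function $(T-t)^{-\alpha}U(r/(T-t))$ solves \eqref{eq:nlw} if
\begin{equation}\label{eq:profile}
(1-y^2)U''+\Big(\frac2y-(2+2\alpha)y\Big)U'-\alpha(\alpha+1)U+|U|^{p-1}U=0.
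\end{equation}
A \emph{profile} is a solution of \eqref{eq:profile} which is smooth on $[0,1]$. The constant profiles $\ne0$ give ODE blow-up. Bizo\'n, Chmaj and Tabor~\cite{BCT}, whose numerics motivated~\cite{KS}, observed for $p=7$ that large data tuned to the threshold approach a nonconstant profile. This profile did not depend on the family of data, as in Choptuik's critical collapse~\cite{Ch}.

Let $X$ be the space of radial pairs $f$ such that the odd functions $w_j(r)=rf_j(|r|)$ satisfy $w_1\in C^2(\R)$, $w_2\in C^1(\R)$ and
\[
\|f\|_X:=\sup_r\big[\jr^{3/4}(|w_1'|+|w_2|)+\jr^{7/4}(|w_1''|+|w_2'|)\big]<\infty .
\]
It embeds in $\dot H^1\times L^2$, and it contains $(W,0)$, the data of~\cite{KS}, and all radial Schwartz pairs. Let $\cG_p\subset X$ be the set of data whose solution exists for all $t\ge0$. The \emph{threshold} is its boundary $\pr\cG_p$.

\begin{theorem}\label{thm:main}
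For every $A>0$ there is $p_A>5$ with the following property. If $5<p<p_A$, there is a finite set $\mathcal U$ of positive nonconstant profiles such that for all $\|f\|_X<A$:
\begin{enumerate}
\item[(a)] If $f\in\cG_p$, then $f$ is an interior point of $\cG_p$, the solution scatters in $\dot H^1\times L^2$, and $|u(t,r)|\le C_Ar^{-\alpha}$ for all $t\ge0$.
\item[(b)] If $f\in\pr\cG_p$, then the solution blows up at a finite time $T$, and $|u(t,r)|\le C_u(T-t+r)^{-\alpha}$. There are $U\in\mathcal U$ and $\iota\in\{\pm1\}$ such that
\begin{equation}\label{eq:conv}
\lim_{t\to T}\ \sup_{0\le y\le1}\big|(T-t)^\alpha u(t,(T-t)y)-\iota U(y)\big|=0 .
\end{equation}
\end{enumerate}
\end{theorem}

No closeness to a special solution and no bound on the blow-up rate is assumed. In this range the threshold contains no global solution, no type~II blow-up and no discretely self-similar blow-up other than \eqref{eq:conv}. The second theorem identifies the profile. Let $c_*=\sqrt3\,\pi/8$.

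\begin{theorem}\label{thm:univ}
For $p>5$ close to $5$ there is exactly one positive profile $U_p$ with $U_p(1)^2\le\frac32c_*(p-5)$. As $p\to5$ one has $U_p(1)^2/(p-5)\to c_*$, and $\lambda_p^\alpha U_p(\lambda_pr)\to W(r)$ for $r>0$ with suitable $\lambda_p\to0$. Let $f^0\in X$ satisfy one of the following conditions:
\begin{enumerate}
\item[(i)] $\|f^0\|_{\dot H^1\times L^2}^2<\frac43\|\nabla W\|_2^2$;
\item[(ii)] the solution with $p=5$ and data $f^0$ is global, and as $t\to\infty$ it is the sum of $(\pm\lambda(t)^{-1/2}W(\cdot/\lambda(t)),0)$, a free wave, and $o_{\dot H^1\times L^2}(1)$, where $\lambda(t)/t\to0$.
\end{enumerate}
Then there is $\eps>0$ such that \eqref{eq:conv} holds with $U=U_p$ whenever $5<p<5+\eps$, $f\in\pr\cG_p$ and $\|f-f^0\|_X<\eps$. Moreover, the distance from $(W,0)$ to $\pr\cG_p$ tends to zero as $p\to5$.
\end{theorem}

Condition (ii) holds on the manifold of~\cite{KS}, but it involves no smallness. It is the one-bubble case of the soliton resolution theorem of Duyckaerts, Kenig and Merle~\cite{DKM1}.

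Nonconstant profiles for supercritical powers were constructed in~\cite{BMW,DD}, and \eqref{eq:profile} was studied earlier in~\cite{KW}. Radial solutions which stay bounded in the critical Sobolev space scatter~\cite{DKM2,DR}, but this does not describe the others. For the cubic equation in $\R^7$, Glogi\'c and Sch\"orkhuber~\cite{GS} proved codimension one stability of an explicit nonconstant profile, which is a local result. We know of no earlier large data classification of threshold solutions for an energy supercritical wave equation. Our models are the results of Matano and Merle~\cite{MM} for the heat equation, which use intersection numbers, and the work of Merle, Rapha\"el and Szeftel~\cite{MRS}, where self-similar blow-up bifurcates from a soliton of the Schr\"odinger equation.

The theorems do not settle the conjecture of~\cite{BCT} in full. The exponent $p_A$ depends on $A$ and is not explicit, so $p=7$ is not covered. We also do not prove that $U_p$ is the generic element of $\mathcal U$ away from the data in Theorem~\ref{thm:univ}.

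The proof has the shape of the parabolic theory of Giga--Kohn~\cite{GK} and Struwe~\cite{St}, which rests on a monotonicity formula. For waves, the Lyapunov functional of Antonini--Merle~\cite{AM} and Merle--Zaag~\cite{MZ} is known to be monotone only for $p\le3$. Its substitutes for larger $p$ are not scale invariant~\cite{HZ,KSV}. Our main observation is that a null version of this functional is again monotone, up to a boundary term, under two conditions: the solution is small on the backward light cone, and it is large on only a small proportion of the scales inside the cone.

Section~\ref{sec:boost} introduces a positive local energy which counts the scales where the solution is large. In Section~\ref{sec:mono} we prove the monotonicity formula, and use it to bound this energy at all points of the axis and all scales. Theorem~\ref{thm:main} is proved in Section~\ref{sec:profile}. The facts about \eqref{eq:profile}, and Theorem~\ref{thm:univ}, are left to Section~\ref{sec:ode}.

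\section{The boost energy}\label{sec:boost}

We always assume $0<\theta\le\frac1{10}$, so that $p<6$ and $m\le0.55$. Implicit constants depend on $A$ but not on $p$, unless we say otherwise. Let $w=ru$, $L=\pr_t+\pr_r$, $\Lb=\pr_t-\pr_r$, $N=r|u|^{p-1}u$ and $F=|u|^{p+1}/(p+1)$. Then $L\Lb w=N$ and $w(t,0)=0$. In particular,
\begin{equation}\label{eq:in}
Lw(t,r)=Lw(0,t+r)+\int_r^{t+r}N(t+r-r',r')\,dr' .
\end{equation}
Iteration in d'Alembert's formula gives the usual local theory. There is a unique maximal solution with $w\in C^2$, and it continues as long as $u$ is bounded. On compact time intervals $u,\nabla_{t,r} w=O(\jr^{-3/4})$, with continuous dependence on $f$ in this weighted norm. Also, $w$ depends continuously on $(f,p)$ in $C^1_{\rm loc}$. Since $\int_{R_0}^\infty r^{2-3p/4}dr$ is small for large $R_0$, the same iteration gives $R_0=R_0(A)$ such that
\begin{equation}\label{eq:far}
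|u(t,r)|\les r^{-3/4}\qquad\text{for } r\ge t+R_0 .
\end{equation}
The solutions with $\|f\|_X<A$ are uniformly bounded on a common time interval. We apply one fixed scaling $u\mapsto\lambda^\alpha u(\lambda t,\lambda r)$ to make this interval $[0,2]$, and enlarge $A$. The global solutions in Theorem~\ref{thm:main} then belong to the following class.

\begin{defi}
A solution is \emph{admissible} if it exists for all $t\ge0$, $\|f\|_X\le A$, and $|u|\le A$ for $0\le t\le2$.
\end{defi}

In this section and the next, $u$ is admissible. For $t_0>0$ let $B=r\pr_t+(t-t_0)\pr_r$ be the boost about $(t_0,0)$, and set
\[
H(t_0,b)=\iint_{\{t>0,\ |t-t_0|<r,\ t-r>t_0-b\}}\frac{(Bu)^2}{2r}\,dr\,dt,\qquad h(t_0,b)=b^{-\theta}H(t_0,b).
\]
Then $H$ increases with $b$, and $h$ is scale invariant. Let $z$ be $(t-t_0)/r$ truncated to $[-1,1]$, and put $\gamma_0=(1-z)/2$, $\gamma_1=(1-z^2)/4$. Note that $0\le\gamma_0\pm\gamma_1\le\min(1,1-z)$. The following identity is of Morawetz type; see~\cite{Na} for related ones.

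\begin{lemma}\label{lem:boost}
One has
\begin{equation}\label{eq:total}
H(t_0,\infty)\le\frac1{8\pi}\|f\|^2_{\dot H^1\times L^2}\le M_0=M_0(A).
\end{equation}
If $b\le t_0$, then, with the integral taken along the ray $t=t_0-b+r$,
\begin{equation}\label{eq:ray}
H(t_0,b)=\int_0^\infty\Big[\frac{\gamma_0+\gamma_1}2(Lu)^2-(\gamma_0-\gamma_1)F\Big]r^2\,dr .
\end{equation}
On this ray $\gamma_0\pm\gamma_1\le\min(1,b/r)$, and $(\gamma_0,\gamma_1)=(1,0)$ for $r\le b/2$.
\end{lemma}

\begin{proof}
With $e_\pm=\frac12(u_t^2+u_r^2)\pm F$, the equation gives
\[
\pr_t(r^2e_-)=\pr_r(r^2u_tu_r),\qquad \pr_t(r^2u_tu_r)-\pr_r(r^2e_+)=r(u_r^2-u_t^2-2F).
\]
Let $j^0=r^2(\gamma_0e_-+\gamma_1u_tu_r)$ and $j^1=-r^2(\gamma_0u_tu_r+\gamma_1e_+)$. Where $|z|<1$ we have $2r(\pr_t\gamma_0,\pr_r\gamma_0,\pr_t\gamma_1,\pr_r\gamma_1)=(-1,z,-z,z^2)$. The terms containing $F$ cancel, and
\begin{equation}\label{eq:div}
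\pr_tj^0+\pr_rj^1=-\frac{(Bu)^2}{2r}\,\mathbf 1_{|t-t_0|<r}.
\end{equation}
The integrand of \eqref{eq:ray} is $j^0-j^1$, and
\[
j^0=r^2\Big[\frac{\gamma_0+\gamma_1}4(Lu)^2+\frac{\gamma_0-\gamma_1}4(\Lb u)^2-\gamma_0F\Big].
\]
It remains to discard the boundary terms at $t=\infty$. We claim that as $R\to\infty$
\begin{equation}\label{eq:growth}
\int_R^{2R}\!\!\int_{\R^3}\big(|\nabla_{t,x}u|^2+|u|^{p+1}\big)\,dx\,dt\les R^{1+\theta}.
\end{equation}
Let $\eta=\eta_1(t/R)^4$, where $\eta_1$ is a cut-off supported in $(\frac12,3)$ and equal to one on $[1,2]$. Let $\zeta=\eta\,\chi(r/R)$, where $\chi$ is a cut-off equal to one on $[0,4]$. Then
\[
\iint\zeta\,(u_t^2-|\nabla u|^2+|u|^{p+1})\,dx\,dt=\frac12\iint u^2\,\Box\zeta\,dx\,dt .
\]
Put $Y=\iint\eta|u|^{p+1}$. Conservation of energy gives $\iint\eta|\nabla_{t,x}u|^2\le CR+Y/3$. Since $|\Box\zeta|\les R^{-2}\eta^{1/2}$, H\"older's inequality and \eqref{eq:far} yield $Y\les R+R^{\frac{2p-6}{p+1}}Y^{\frac2{p+1}}$. This proves \eqref{eq:growth}.

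Multiply \eqref{eq:div} by a cut-off in $t$ which decreases from $1$ to $0$ on $[R,2R]$. For these times $\gamma_0\pm\gamma_1=O_{t_0}(1/R)$ in $r\le t+R_0$, so the error from this region is $O(R^{\theta-1})$. This gives \eqref{eq:ray}. In $r\ge t+R_0$ we use $j^0\ge-r^2F$ and \eqref{eq:far}, which gives \eqref{eq:total}.
\end{proof}

Let $M=M_0+1$. We shall run a continuity argument in $S\ge0$ for the statement
\begin{equation}\label{eq:boot}
h(t_0,b)\le M\qquad\text{whenever } t_0\ge1,\ b>0,\ t_0-b\le S .
\end{equation}
It holds for $S=0$ by \eqref{eq:total}. We assume \eqref{eq:boot} until the end of Section~\ref{sec:mono}. No constant will depend on $S$.

\begin{lemma}\label{lem:point}
In the region $0\le t\le S+4r$ one has
\begin{equation}\label{eq:point}
|u|+|Lw|+r|L^2w|+r|N|\les r^{-\alpha},\qquad \int_r^{2r}|\nabla_{t,r}w|^2(t,r')\,dr'\les r^\theta .
\end{equation}
\end{lemma}

\begin{proof}
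We first bound $u$ and the integral. For $t\le1$ this is the local theory. Let $1\le t_1\le S+4\rho$, and rescale so that $\rho=1$. By \eqref{eq:boot} with $b=5$, the boosts of $u$ about $t_1$ and about $t_1+\frac12$ are bounded in $L^2(Q)$, where $Q=[t_1,t_1+\frac12]\times[\frac12,4]$. Hence so are $u_r$ and $u_t$. If $c$ is the mean of $u$ on $Q$, then $\|u-c\|_{L^{12}(Q)}\les1$. Testing \eqref{eq:nlw} against a fixed nonnegative bump function in $Q$ gives $|c|^p\les1+|c|^{p-1}$. So $w$ is bounded in $H^1(Q)$ and $N$ in $L^2(Q)$. Choose a time at which $(w,w_t)$ is bounded in $H^1\times L^2(\frac12,4)$. The one-dimensional energy estimate then bounds $(w,w_t)(t_1)$ in $H^1\times L^2(1,2)$, and thus also $u(t_1,1)$.

The bounds on $N$ and $Lw$ follow, the latter from \eqref{eq:in}. Finally, $L^2w$ obeys \eqref{eq:in} with the source $LN=|u|^{p-1}(pLw-(p-1)u)=O(r^{-2-\alpha})$.
\end{proof}

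We measure the size of $u$ at scale $\rho$ about $(t_0,0)$ by
\[
\omega(t_0,\rho)=\rho^\alpha\sup\{|u(t,\rho)|:\ t\ge0,\ |t-t_0|\le\rho\}.
\]

\begin{lemma}\label{lem:bad}
For every $\eps>0$ there are $\eta>0$ and $K>1$ such that if $0<t_0\le S+2\rho$ and $\omega(t_0,\rho)>\eps$, then
\begin{equation}\label{eq:cost}
H(t_0,4\rho)-H(t_0,\rho/K)\ge\eta\rho^\theta .
\end{equation}
If $\theta$ is small and $0<\rho_1<\rho_2\le t_0\le S+2\rho_1$, then
\begin{equation}\label{eq:sparse}
\int_{\rho_1}^{\rho_2}\omega(t_0,\rho)^{p-1}\frac{d\rho}\rho\le C+\frac1{100}\log\frac{\rho_2}{\rho_1}.
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$. By Lemma~\ref{lem:point}, $w$ is uniformly $C^{1/2}$ in $r$ and Lipschitz along outgoing rays. So there is $c=c(\eps)>0$ such that $|u|\ge\eps/2$ on a disc $D$ of radius $c$ inside $\{t>0,\ |t-t_0|\le r-c,\ 1\le r\le\frac32\}$. The flow $\varphi_s$ of $B$ preserves area and multiplies $r\pm(t-t_0)$ by $e^{\pm s}$. By \eqref{eq:point} there is $s_0=s_0(\eps)$ such that $|u|\le\eps/4$ on $\varphi_{s_0}D$. Hence
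\[
\frac\eps4|D|\le\int_0^{s_0}\iint_{\varphi_sD}|Bu|\,dr\,dt\,ds .
\]
On the region swept out, $ce^{-s_0}\le r-(t-t_0)\le3$ and $r\le3e^{s_0}$. Cauchy--Schwarz gives \eqref{eq:cost}.

Take $\eps=\frac1{10}$ and $t_0\ge1$. By \eqref{eq:boot} and the monotonicity of $H$, we have $h(t_0,b)\les1$ for $b\ge\rho_1/K$. By \eqref{eq:cost}, the $d\rho/\rho$ measure of $\{\rho\in[\rho_1,\rho_2]:\omega>\eps\}$ is at most a constant times
\[
\int_{\rho_1/K}^{4\rho_2}b^{-\theta}\,dH\le h(t_0,4\rho_2)+\theta\int_{\rho_1/K}^{4\rho_2}h\,\frac{db}b\les1+\theta\log\frac{\rho_2}{\rho_1}.
\]
Since $\omega\les1$, this implies \eqref{eq:sparse}. For $t_0\le1$ we simply use $\omega\le A\rho^\alpha$.
\end{proof}

\section{The monotonicity scheme: a priori bounds}\label{sec:mono}

Fix $t_0\ge1$ and $0<b_*\le t_0$ with $t_0-b_*\le S$. In the backward light cone of $(t_0,0)$ we use the variables
\[
a=t_0-t-r,\quad b=t_0-t+r,\quad \sigma=\log\frac{t_0}b,\quad x=\frac ab,\quad w=b^mv(\sigma,x),
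\]
with $0\le\sigma\le\sigma_*=\log(t_0/b_*)$ and $0\le x\le1$. The cone is $x=0$ and the axis is $x=1$. The lines $\sigma={\rm const}$ are outgoing rays. The equation $4w_{ab}=N$ becomes
\begin{equation}\label{eq:v}
-(v_{x\sigma}+xv_{xx}+\alpha v_x)=\Phi_v(x,v),\qquad \Phi=\Big(\frac2{1-x}\Big)^{p-1}\frac{|v|^{p+1}}{4(p+1)},
\end{equation}
with $v(\sigma,1)=0$. Write $\psi=v_\sigma$, $v_0=v(\cdot,0)$ and $\psi_0=\psi(\cdot,0)$. Lemma~\ref{lem:point} gives
\begin{equation}\label{eq:vb}
|\pr_x^jv|\les(1-x)^{m-j}\quad(j=0,1,2),\qquad \int_I\psi_0^2\,d\sigma\les1\quad\text{if }|I|\le1 .
\end{equation}
For the last bound, note that $\psi_0=mv_0-b^\alpha w_b$. Since $\pr_aw_b=N/4$, the $L^2$ bound for $w_b$ passes along outgoing rays from horizontal segments to the cone. Define
\[
E(\sigma)=\int_0^1(v_x^2-2\Phi)\,dx,\qquad \cE(\sigma)=\int_0^1(x^\alpha v_x^2-2x^{-m}\Phi)\,dx .
\]
Both are $O(1/\theta)$, because $v_x^2+\Phi\les(1-x)^{\theta-1}$. Multiply \eqref{eq:v} by $2x^{-m}\psi$ and integrate. As $\psi(\sigma,1)=0$,
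\begin{equation}\label{eq:lyap}
\cE'=\int_0^1x^{-m}\pr_x(\psi^2)\,dx=-\psi_0^2+m\int_0^1\frac{\psi^2-\psi_0^2}{x^{1+m}}\,dx .
\end{equation}
The last integral has no sign, but it vanishes for an outgoing free wave. We control it by solving the linearized equation inward from the cone.

\begin{lemma}\label{lem:volt}
Let $4Y_{ab}=qY$ with $|q|\le p|u|^{p-1}$, and suppose $|Y_a(a,t_0)|\les t_0^{-\alpha}$ for $0\le a\le t_0/e$. Then for $1\le\sigma\le\sigma_*$ and $x<1$,
\[
|Y(a,b)-Y(0,b)|\les(1-x)^{-\frac1{10}}\Big[at_0^{-\alpha}+\int_0^a\!\!\int_b^{t_0}|q(a',b')|\,|Y(0,b')|\,db'da'\Big].
\]
\end{lemma}

\begin{proof}
Denote the bracket by $P$, and let $(t,r)$ correspond to $(a,b)$. Put $Z(a',b')=Y(a',b')-Y(0,b')$. On the rectangle $[0,a]\times[b,t_0]$,
\[
|Z(a',b')|\le CP+\frac14\int_0^{a'}\!\!\int_{b'}^{t_0}|q||Z| .
\]
The line $b'-a'=\ell$ meets the rectangle in a segment of $a'$-length at most $\min(\ell,b)$. On it $r'=\ell/2$ and $|t'-t|\le r'$, so $\frac14|q|\le p\,\omega(t,\ell/2)^{p-1}\ell^{-2}$. The supremum $Z^*(\ell)$ of $|Z|$ on this segment therefore satisfies
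\[
Z^*(\ell)\le CP+\int_\ell^{t_0}p\,\omega(t,\ell'/2)^{p-1}\frac{\min(\ell',b)}{\ell'^2}Z^*(\ell')\,d\ell' .
\]
We have $b\le t\le S+r$. By \eqref{eq:sparse} for $\ell'\le b$, and $\omega\les1$ for $\ell'\ge b$, the kernel has integral at most $C+\frac1{10}\log\frac1{1-x}$ over $[b-a,t_0]$. Gronwall's inequality finishes the proof.
\end{proof}

The size of the solution on the cone is measured by
\[
\delta(\sigma)=e^{-\sigma/4}+\sup_{0\le\sigma'\le\sigma}e^{-(\sigma-\sigma')/4}|v_0(\sigma')| .
\]
Note that $\delta\les1$, and that $\delta(\sigma')\le e^{(\sigma-\sigma')/4}\delta(\sigma)$ for $\sigma'\le\sigma$.

\begin{prop}\label{prop:mono}
For $0\le\sigma\le\sigma_*$ one has
\begin{equation}\label{eq:core}
r^2|u|^{p-1}\les\Big(\frac{\delta(\sigma)}{1-x}\Big)^{\frac1{10}}.
\end{equation}
If $\delta_0=\delta_0(A)$ is small and $\delta\le2\delta_0$ on $I=[\sigma_1,\sigma_2]\subset[1,\sigma_*]$, then
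\begin{gather}
\|\psi(\cdot,x)-\psi_0\|_{L^2(I)}\les x(1-x)^{-\frac14}\big[\delta_0^{\frac1{10}}\|\psi_0\|_{L^2(I)}+\delta(\sigma_1)^{\frac1{10}}\big],\label{eq:obs}\\
\cE(\sigma_2)+\frac12\int_I\psi_0^2\,d\sigma\le\cE(\sigma_1)+C\delta(\sigma_1)^{\frac15}.\label{eq:mono}
\end{gather}
\end{prop}

\begin{proof}
Let $k_x(j)=e^{mj}/(e^j-x)$. If $Y(0,b)=b^mg(\sigma)$, then
\[
\int_0^a\!\!\int_b^{t_0}\frac{|Y(0,b')|}{(b'-a')^2}\,db'da'=xb^m\int_0^\sigma k_x(j)|g(\sigma-j)|\,dj ,
\]
and $\int_0^\infty k_x(j)e^{j/4}dj\les\log\frac2{1-x}$. Apply Lemma~\ref{lem:volt} to $Y=w$, with $q=|u|^{p-1}\les(b'-a')^{-2}$. For $\sigma\ge1$ this gives $|v|\les\delta(\sigma)(1-x)^{-1/5}$. Hence $r^\alpha|u|\les\min(1,\delta(\sigma)/(1-x))$, which implies \eqref{eq:core}. For $\sigma\le1$, \eqref{eq:core} follows from \eqref{eq:point}.

Next take $Y=b^m\psi=mw-aw_a-bw_b$. By scale invariance it solves $4Y_{ab}=p|u|^{p-1}Y$. The condition on $Y_a$ follows from \eqref{eq:point}. We bound $q$ by \eqref{eq:core}, noting that $x'\le x$ on the rectangle, and obtain
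\[
|\psi(\sigma,x)-\psi_0(\sigma)|\les x(1-x)^{-\frac15}\Big[e^{-\sigma/4}+\int_0^\sigma k_x(j)\,(\delta^{\frac1{10}}|\psi_0|)(\sigma-j)\,dj\Big].
\]
By Young's inequality, the $L^2(I)$ norm of the integral is at most $C\log\frac2{1-x}$ times
\[
\big\|e^{-(\sigma_1-\sigma)_+/4}\delta^{\frac1{10}}\psi_0\big\|_{L^2(0,\sigma_2)}\les\delta_0^{\frac1{10}}\|\psi_0\|_{L^2(I)}+\delta(\sigma_1)^{\frac1{10}}=:P .
\]
Here we used \eqref{eq:vb} for $\sigma<\sigma_1$. This proves \eqref{eq:obs}. It follows that the last term of \eqref{eq:lyap} has integral $O(P\|\psi_0\|_{L^2(I)}+P^2)$ over $I$. For small $\delta_0$ this gives \eqref{eq:mono}.
\end{proof}

We fix $\delta_0$, subject also to the smallness conditions in Section~\ref{sec:ode}, which depend only on $A$. To compare $\cE$ with the boost energy, write $h(\sigma)=h(t_0,t_0e^{-\sigma})$. Let $\mu\ge0$ be the measure $b^{-\theta}dH$ in the variable $\sigma$. Then
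\begin{equation}\label{eq:mu}
h(\sigma_2)=h(\sigma_1)-\mu([\sigma_1,\sigma_2])+\theta\int_{\sigma_1}^{\sigma_2}h\,d\sigma .
\end{equation}

\begin{lemma}\label{lem:quiet}
For every $\eps>0$ there are $\eta,K>0$ such that if $K\le\sigma\le\sigma_*$ and $\mu([\sigma-K,\sigma+K])\le\eta$, then
\begin{equation}\label{eq:quiet}
\delta(\sigma)+|h(\sigma)-E(\sigma)|+|h(\sigma)-\cE(\sigma)|\le\eps .
\end{equation}
Let $\Lambda=\theta^{-1/2}$. There is a positive function $\eps(\theta)$, tending to zero with $\theta$, such that every interval of length $\Lambda$ in $[0,\sigma_*]$ contains a point, at distance at least $\frac12\sqrt\Lambda$ from its ends, where \eqref{eq:quiet} holds with $\eps=\eps(\theta)$.
\end{lemma}

\begin{proof}
Consider any sequence of such configurations with $\eta\to0$ and $K\to\infty$, the exponent being allowed to vary. Rescale so that $\sigma$ corresponds to $b=1$; then $t_0\to\infty$. By \eqref{eq:cost}, $\omega(t_0,\rho)\to0$ locally uniformly in $\rho\ge\frac12$. Hence $\delta(\sigma)\to0$. Together with \eqref{eq:core}, this shows that $u\to0$ at each point of $\{b\ge1,\ r>0\}$, inside and outside the backward cone. By \eqref{eq:in}, \eqref{eq:point} and dominated convergence, $Lw\to0$ at each point $r>0$ of the ray $b=1$.

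Since $r^2(Lu)^2=(Lw)^2-L(w^2/r)$, the part $r\le\frac12$ of \eqref{eq:ray} equals $E(\sigma)-v_0(\sigma)^2$. For $r\ge\frac12$ the integrand is $O(r^{-1-2\alpha})$. The integrand of $\cE-E$ is $O(x^{-m})$, because $x^\alpha-1$ and $x^{-m}-1$ vanish at $x=1$. Both integrands tend to zero pointwise, and they have integrable majorants independent of $p$. This proves \eqref{eq:quiet}.

By \eqref{eq:mu} and \eqref{eq:boot}, an interval of length $\Lambda$ has $\mu$-measure at most $2M$. So it has a subinterval of length $\sqrt\Lambda$ and measure $O(\Lambda^{-1/2})$. We take its midpoint.
\end{proof}

Let $\eta_0,K_0$ be the constants of this lemma for $\eps=\delta_0$. The last term of \eqref{eq:mu} allows $h$ to grow like $e^{\theta\sigma}$, which is the supercritical nature of the problem. We now show that this growth does not occur.

\begin{prop}\label{prop:almost}
Let $\kappa>0$. If $\theta$ is small in terms of $A$ and $\kappa$, then every admissible solution satisfies \eqref{eq:boot} for all $S$, and
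\begin{equation}\label{eq:almost}
h(t_0,b)\le h(t_0,b')+\kappa\qquad\text{for } t_0\ge1,\ 0<b\le b'\le t_0 .
\end{equation}
\end{prop}

\begin{proof}
We may assume $\kappa\le\min(\frac12,\frac14\eta_0)$. We first prove \eqref{eq:almost} for $t_0-b\le S$, assuming \eqref{eq:boot}. If it fails, there is $[\sigma_1,\sigma_2]\subset[0,\sigma_*]$ on which
\[
h(\sigma_1)\le h\le h(\sigma_2)=h(\sigma_1)+\kappa .
\]
By \eqref{eq:mu} its length is at least $\kappa/(\theta M)\ge2\Lambda$, and each subinterval of length $2K_0$ has $\mu$-measure at most $\kappa+2\theta MK_0\le\eta_0$. So $\delta\le\delta_0$ on $[\sigma_1+K_0,\sigma_2-K_0]$. Choose $\sigma_1'\in[\sigma_1,\sigma_1+\Lambda]$ and $\sigma_2'\in[\sigma_2-\Lambda,\sigma_2]$ by the second part of Lemma~\ref{lem:quiet}. We apply \eqref{eq:mono} between these two points and \eqref{eq:mu} outside. This gives
\[
\kappa=h(\sigma_2)-h(\sigma_1)\le2\theta M\Lambda+2\eps(\theta)+C\eps(\theta)^{1/5},
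\]
which is false for small $\theta$.

Since $h(t_0,b)\le M_0$ for $b\ge1$, we have improved the constant in \eqref{eq:boot} to $M_0+\frac12$. To extend \eqref{eq:boot} to a slightly larger $S$, we only need to consider $b\le1\le t_0\le S+2$. In \eqref{eq:ray} we then use \eqref{eq:point} for $r\ge1$ and the regularity of $u$ for $r\le1$. It follows that $h$ is continuous on this set and that $H(t_0,b)\le C_{u,S}\,b\log(2/b)$. So $h\to0$ uniformly as $b\to0$, and \eqref{eq:boot} extends by compactness. The set of $S$ for which \eqref{eq:boot} holds is also closed, so it is $[0,\infty)$.
\end{proof}

\section{The monotonicity scheme: the blow-up profile}\label{sec:profile}

From now on, all the preceding estimates are available with $S=\infty$. We first show that small solutions are regular.

\begin{lemma}\label{lem:decay}
There is an absolute constant $c_0>0$ with the following property. Let $\frac25\le\nu\le\frac34$ and $\tau=t-t_1$. Let $u$ be any solution in $\{t_1\le t\le t_2,\ \tau+r\le R\}$ with $r^\alpha|u|\le c_0$, and with $|u|+|Lw|\le Dr^{-\nu}$ at $t=t_1$. Then in this region, with absolute constants,
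\[
|u|\les Dr^{-\frac14}(\tau+r)^{\frac14-\nu},\qquad |u|\les D\tau^{-\nu}+D^p\tau^{2-p\nu}.
\]
\end{lemma}

\begin{proof}
Let $\Theta=\sup r^{1/4}(\tau+r)^{\nu-1/4}|u|<\infty$. We have $|N|\le c_0^4|u|/r$, and $\tau+r$ is constant on incoming rays. Hence
\[
|Lw|\le(D+4c_0^4\Theta)\,r^{-\frac14}(\tau+r)^{\frac14-\nu}.
\]
Integrate this along the outgoing ray which ends at $(t,r)$ and starts on the axis or at $t=t_1$. On that ray $\tau'+r'\ge(\tau+r)r'/(2r)$. We get $\Theta\les D+c_0^4\Theta$, which is the first bound. Inserting it into $N$ gives $|Lw|\les D(\tau+r)^{-\nu}+D^p(\tau+r)^{2-p\nu}$, since $r^{1-p/4}$ is integrable at $0$. If $r\le\tau/2$, then $u$ is an average of $Lw$ over points with $\tau'\ge\tau/2$, and the second bound follows. If $r\ge\tau/2$, it follows from the first.
\end{proof}

By \eqref{eq:cost} there is $\kappa_1=\kappa_1(A)>0$ such that $h(t_0,4\rho)\le2\kappa_1$ implies $\omega(t_0,\rho)\le c_0/2$. We take $\theta$ so small that Proposition~\ref{prop:almost} holds with $\kappa=\min(\kappa_1,\frac14\eta_0)$, that $3\eps(\theta)\le\kappa_1$, and that $4\theta MK_0\le\eta_0$. This defines $p_A$. For admissible solutions, $t_0\ge1$ and $b\le t_0$, we then have
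\begin{equation}\label{eq:small}
h(t_0,b)\le\kappa_1\quad\Longrightarrow\quad\omega(t_0,\rho)\le c_0/2\ \text{ for all }\rho\le b/4 .
\end{equation}
In the rest of this section $p\in(5,p_A)$ is fixed.

\begin{lemma}\label{lem:reg}
There are $\eps_1,K_1>0$, depending on $A$ and $p$, with the following property. If $u$ is admissible, $t_1-K_1\rho\ge1$, and $r^\alpha|u|\le\eps_1$ for $\rho/K_1\le r\le K_1\rho$, $|t-t_1|\le K_1\rho$, then $\|u(t_1)\|_\infty\les\rho^{-\alpha}$.
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$, and let $|t_0-t_1|\le1$. The integrand in \eqref{eq:ray} for $b=1$ is $O(r^{-2\alpha}\jr^{-1})$, which is integrable because $\theta>0$. By \eqref{eq:in} and \eqref{eq:point}, it tends to zero locally uniformly in $r>0$ as $\eps_1\to0$ and $K_1\to\infty$. So we can arrange $h(t_0,1)\le\kappa_1$. By \eqref{eq:small}, $r^\alpha|u|\le c_0$ for $|t-t_1|\le1$ and $r\le\frac14$. Lemma~\ref{lem:decay}, with $\nu=\alpha$, $R=\frac14$ and initial time $t_1-\frac18$, bounds $u(t_1,r)$ for $r\le\frac18$. For larger $r$ we use \eqref{eq:point}.
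\end{proof}

Let $\cV$ be the set of functions $v(x)$ which are locally uniform limits on $\R\times[0,1]$ of sequences $v_n(\sigma_n+\sigma,x)$. Here $v_n$ belongs to an admissible solution and a center $t_n\ge2$, while $\sigma_n\to\infty$ and $\delta_n(\sigma_n)\le2\delta_0$. By \eqref{eq:vb} and a diagonal argument, $\cV$ is compact in $C[0,1]$.

Each $v\in\cV$ is a stationary solution of \eqref{eq:v} which obeys \eqref{eq:vb} and $|v(0)|\le2\delta_0$. It corresponds to a solution $U$ of \eqref{eq:profile} through
\[
V:=r^\alpha u=y^\alpha U=\Big(\frac2{1-x}\Big)^mv,\qquad y=\frac{1-x}{1+x}=\frac1{\cosh s}.
\]
Passing to the limit in \eqref{eq:core}, and in \eqref{eq:sparse} on a time slice, we find
\begin{equation}\label{eq:Vb}
|V|^{p-1}\les\Big(\frac{\delta_0}{1-x}\Big)^{\frac1{10}},\qquad \int_0^x\frac{|V|^{p-1}}{1-x'}\,dx'\le C+\frac1{100}\log\frac1{1-x}.
\end{equation}
In the variable $s\in(0,\infty)$ the equation reads
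\begin{equation}\label{eq:V}
V''-\theta\coth s\;V'=G'(V),\qquad G(V)=\frac{\alpha m}2V^2-\frac{|V|^{p+1}}{p+1},
\end{equation}
and therefore
\begin{equation}\label{eq:ham}
\big(\tfrac12V'^2-G(V)\big)'=\theta\coth s\;V'^2 .
\end{equation}

\begin{lemma}\label{lem:V}
If $v\in\cV$, then $U$ is a profile. It is either zero, or nonconstant and without zeros. The profiles of all elements of $\cV$ near $v$ are uniformly bounded.
\end{lemma}

\begin{proof}
By \eqref{eq:vb}, $V$ and $V'$ are bounded. So $V'\in L^2$ by \eqref{eq:ham}, and as $s\to\infty$ we have $V'\to0$ while $V$ tends to a zero of $G'$. A nonzero limit has $|V|^{p-1}=\alpha m>\frac15$, which \eqref{eq:Vb} excludes. Thus $V\to0$ as $y\to0$.

Lemma~\ref{lem:reg} now applies to the approximating solutions, with $\rho$ a fixed small multiple of $t_n-t_1$. It shows that $U$ is bounded. The same multiple works for all elements of $\cV$ near $v$. A bounded solution of \eqref{eq:profile} has a removable singularity at $y=0$. Since $v'$ is bounded near $x=0$,
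\[
v'(x)=-\int_0^1\xi^{-m}\Phi_v(\xi x,v(\xi x))\,d\xi .
\]
So $v$ is determined by $v(0)$, and it is smooth at $x=0$. By \eqref{eq:ham}, $V'^2\le2G(V)$, so $V$ has no zero unless $V\equiv0$. Finally, $|U(1)|\le4\delta_0$ excludes the nonzero constants.
\end{proof}

\begin{prop}\label{prop:finite}
The set $\cV$ is finite.
\end{prop}

This is proved in Section~\ref{sec:finite}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) The bound $|u|\les r^{-\alpha}$ is \eqref{eq:point}. Choose $t_1\ge1$ with $M_0t_1^{-\theta}\le\kappa_1$. By \eqref{eq:total} and \eqref{eq:almost}, $h(t_0,b)\le2\kappa_1$ for all $t_0\ge t_1$ and all $b$. Hence $r^\alpha|u|\le c_0/2$ for $t\ge t_1$. Lemma~\ref{lem:decay} with $\nu=\frac34$ gives
\begin{equation}\label{eq:decay}
|u|\les Dr^{-\frac14}(\tau+r)^{-\frac12},\qquad \tau=t-t_1 .
\end{equation}
So $\||u|^p\|_{L^2(\R^3)}\les D^p\tau^{\frac32-\frac{3p}4}$. This is integrable at infinity, and $u$ scatters.

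Let $\tau_1$ be large in terms of $D$. For data close to $f$, the solution $\tilde u$ exists up to time $t_1+\tau_1$, and it satisfies the hypotheses of Lemma~\ref{lem:decay} there with $2D$. As long as they persist, \eqref{eq:decay} gives $r^\alpha|\tilde u|\le CD\tau^{\alpha-3/4}\le c_0/2$ for $\tau\ge\tau_1$. By continuity they hold on the whole lifespan. The second bound of Lemma~\ref{lem:decay} then excludes blow-up.

(b) By (a), $f\notin\cG_p$, so $2\le T<\infty$. Choose admissible solutions $u_k$ whose data tend to $f$. Then $w_k\to w$ in $C^1_{\rm loc}(\{t<T\})$, and $u$ inherits \eqref{eq:point}. We use the variables of Section~\ref{sec:mono} with $t_0=T$.

Suppose $\delta_k(\sigma)>\delta_0$ and $\sigma\ge K_0$. By Lemma~\ref{lem:quiet} and \eqref{eq:mu}, $h_k$ drops by at least $\eta_0/2$ across $[\sigma-K_0,\sigma+K_0]$. By \eqref{eq:almost} it regains at most $\eta_0/4$ between two such intervals. As $0\le h_k\le M$, the measure of $\{\delta_k>\delta_0\}$ is bounded uniformly in $k$. By Fatou's lemma $\{\delta>\delta_0\}$ has finite measure. If $\delta(\sigma)>\frac32\delta_0$, then $\delta>\delta_0$ on $[\sigma,\sigma+1]$. Therefore $\delta\le\frac32\delta_0$ on some half-line $[\sigma_1,\infty)$.

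For each $\sigma_2$ we may apply Proposition~\ref{prop:mono} to $u_k$ on $[\sigma_1,\sigma_2]$ and let $k\to\infty$. Since $\cE$ is bounded, we obtain $\psi(\cdot,x)\in L^2(\sigma_1,\infty)$ for every $x<1$. With \eqref{eq:vb}, this shows that every sequence of translates $v(\sigma_n+\cdot,\cdot)$, $\sigma_n\to\infty$, has a subsequence converging locally uniformly to a function of $x$ alone. By a diagonal argument the limit lies in $\cV$. The set of these limits is connected and $\cV$ is finite. So $v(\sigma)$ converges to a single $v_\infty\in\cV$.

As in Lemma~\ref{lem:V}, for each $t$ close to $T$ we can apply Lemma~\ref{lem:reg} to $u_k$, $k$ large, with $\rho$ a fixed multiple of $T-t$. Hence $\|u(t)\|_\infty\le C_u(T-t)^{-\alpha}$. Inserting this in \eqref{eq:in} and in its analogue for $L^2w$, we see that $v_{xx}$ is bounded up to $x=1$. So $v(\sigma)\to v_\infty$ in $C^1[0,1]$, and $b^\alpha u=2v/(1-x)$ converges uniformly. This is \eqref{eq:conv}, where $\mathcal U$ consists of the profiles $|U|$ of the nonzero elements of $\cV$, provided $v_\infty\ne0$.

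We have $E(\sigma)\to E(v_\infty)$. By Lemma~\ref{lem:quiet}, for every large $\bar\sigma$ and all $k\ge k(\bar\sigma)$ there is $\sigma_k\in[\bar\sigma,\bar\sigma+\Lambda]$ such that
\begin{equation}\label{eq:density}
|h_k(\sigma_k)-E(v_\infty)|\le3\eps(\theta)\le\kappa_1 .
\end{equation}
Suppose $v_\infty=0$. Then \eqref{eq:density} and \eqref{eq:small} give $r^\alpha|u|\le c_0$ for $T-t\le r\le\rho_0$, with some $\rho_0>0$. By the uniform convergence the same holds for $r\le T-t$ when $t$ is close to $T$. Lemma~\ref{lem:decay} shows that $u$ is bounded near $(T,0)$, and \eqref{eq:point} bounds it elsewhere. This contradicts blow-up at time $T$.
\end{proof}

We record one more consequence of the proof. By \eqref{eq:density} and \eqref{eq:almost},
\begin{equation}\label{eq:upper}
E(v_\infty)\le\liminf_{k\to\infty}H_k(T,b)+o(1)\qquad\text{for every }1\le b\le T ,
\end{equation}
where $o(1)$ depends only on $A$ and $\theta$ and tends to zero with $\theta$.

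\section{ODE theory: the profiles}\label{sec:ode}

\subsection{Finiteness}\label{sec:finite}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
By compactness it suffices to exclude a sequence $v_j\to v$ in $\cV$ with $v_j\ne v$. We have $v_j(0)\ne v(0)$. By Lemma~\ref{lem:V}, the quotients $(v_j-v)/(v_j(0)-v(0))$ solve linear equations with uniformly bounded potentials. They therefore converge to $\psi\in C^1[0,1]$ with
\[
-(x\psi''+\alpha\psi')=q\psi,\qquad q=\frac{p|V|^{p-1}}{(1-x)^2},\qquad\psi(0)=1,\quad\psi(1)=0 .
\]
We compare $\psi$ with the time translation mode $\chi=(1-x)v'+mv$, for which $-w_t=b^{m-1}\chi$. It belongs to $C^1[0,1]$ and satisfies
\[
-(x\chi''+(1+\alpha)\chi')=q\chi,\qquad\chi(1)=0 .
\]
Integrating the derivatives of $x^{\alpha}(\chi'\psi-\chi\psi')$ and $x^{1+\alpha}(\chi'\psi-\chi\psi')$ gives
\[
\int_0^1x^{-m}\chi'\psi\,dx=\int_0^1x^\alpha\chi\psi'\,dx=0 .
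\]
Since $\int_0^1(\chi\psi)'dx=-\chi(0)$, we obtain
\begin{equation}\label{eq:nondeg}
\chi(0)=\int_0^1\big[(x^{-m}-1)\chi'\psi+(x^\alpha-1)\chi\psi'\big]\,dx .
\end{equation}

Let $(Y,c)$ be $(\psi,\alpha)$ or $(\chi,1+\alpha)$. Then $Y'=-x^{-c}\int_0^x\xi^{c-1}qY\,d\xi$, so
\[
|Y(x)|\le|Y(0)|+\int_0^xk(\xi)\,q\,|Y|\,d\xi,\qquad k(\xi)=\xi^{c-1}\int_\xi^1x^{-c}dx .
\]
Here $k\les\xi^{-m}$, and $k=(1-\xi)+O((1-\xi)^2)$ for $\xi\ge\frac12$. Gronwall's inequality and \eqref{eq:Vb} yield
\[
|Y|\les|Y(0)|(1-x)^{-\frac1{10}},\qquad|Y'|\les\delta_0^{\frac1{10}}|Y(0)|(1-x)^{-\frac65}.
\]
The weights in \eqref{eq:nondeg} are $O(x^{-m}(1-x))$. Hence $|\chi(0)|\les\delta_0^{1/10}|\chi(0)|$, with a constant depending only on $A$. As $\delta_0$ is small, $\chi(0)=0$. But $\chi(0)=mv(0)+O(|v(0)|^p)$, so $v(0)=0$ and $v=0$. Then $q=0$ and $\psi\equiv1$, contrary to $\psi(1)=0$.
\end{proof}

\subsection{The limit $p\to5$}

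For $p=5$, equation \eqref{eq:V} has the homoclinic orbit $V_*(s)=(3/4)^{1/4}(\cosh s)^{-1/2}$. It equals $r^{1/2}W(r)$ at $r=\sqrt3e^{-s}$. Put
\[
E_*=\int_\R V_*'^2\,ds=\frac{\sqrt3\,\pi}{16}=\frac{\|\nabla W\|_2^2}{12\pi}.
\]
Thus $4\pi E_*$ is the energy of $W$, and $8\theta E_*\sim c_*(p-5)$.

\begin{lemma}\label{lem:ode}
Fix $\Gamma<2E_*$. For small $\theta$ there is at most one positive profile such that $\beta=U(1)$ satisfies $\beta^2\le8\theta\Gamma$. As $\theta\to0$ these profiles obey $\beta^2/(8\theta)\to E_*$, and $V(s_1+\cdot)\to V_*$ locally uniformly for suitable $s_1\to\infty$.
\end{lemma}

\begin{proof}
We have $V(0)=\beta$, $V'(0)=0$, and $V,V'\to0$ at infinity. By \eqref{eq:ham},
\begin{equation}\label{eq:action}
\int_0^\infty\coth s\;V'^2\,ds=\frac{G(\beta)}\theta\le\Gamma,\qquad-\theta\Gamma\le\frac12V'^2-G(V)\le0 .
\end{equation}
In particular $V$ is bounded and $|V'|\le V/2$. At a critical point $G(V)=O(\theta)$. So it is either a strict minimum with $V$ near $0$, or a strict maximum with $V$ near $V_*(0)$. The point $s=0$ is a minimum, so there is a maximum $s_1$, and $s_1\to\infty$. Centered at any maximum, $V$ converges to $V_*$ in $C^2_{\rm loc}$. Each maximum thus contributes $E_*-o(1)$ to \eqref{eq:action}, and there is only one.

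Hence $V$ increases up to $s_1$ and decreases afterwards. For a large fixed $R$, \eqref{eq:V} gives $V''\ge V/9$ on $|s-s_1|\ge R$. It follows that $V+|V'|\les e^{-|s-s_1|/3}$. Also $|V'|\les\beta s$ for $s\le1$, because $((\sinh s)^{-\theta}V')'=(\sinh s)^{-\theta}G'(V)$. So the integral in \eqref{eq:action} tends to $E_*$, and $\beta^2/(8\theta)\to E_*$.

Suppose there are two such profiles $V\ne\tilde V$ along a sequence $\theta\to0$. Then $\tilde\beta\neq\beta$ and $\tilde\beta/\beta\to1$. Put $\psi=\beta(\tilde V-V)/(\tilde\beta-\beta)$. Each of $V,\tilde V,\psi$ solves an equation
\[
Y''-\theta\coth s\;Y'-\alpha mY=-qY,\qquad0\le q\les V^4+\tilde V^4,
\]
with $Y'=O(s)$ at $s=0$. For $q=0$ a solution is $\phi=(\cosh\frac s2)^{2m}$. With $\varpi=\phi^2(\sinh s)^{-\theta}$,
\[
(\varpi(Y/\phi)')'=-q\varpi\,Y/\phi,\qquad\varpi(s)\int_s^\infty\varpi^{-1}\les1+s^{-\theta}.
\]
Gronwall's inequality gives $|Y|\les|Y(0)|\phi$. For $Y=V$ the potential is $q=V^{p-1}$, so also $V\ge\frac12\beta\phi$ on $[0,s_1-R]$ if $R$ is large. Thus $\beta\phi(s_1)$ is bounded above and below. The same holds for $\tilde V$, so $|s_1-\tilde s_1|\les1$.

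It follows that $|\psi|\les1$ on $[0,s_1+R]$. Beyond this interval $q<\alpha m$, and $\psi$ tends to zero at infinity, so the maximum principle gives $|\psi|\les1$ everywhere. The equation then gives $|\psi'|\les\min(s,1)$. In particular $\tilde V-V\to0$. Along a subsequence $\psi(s_1+\cdot)$ converges to a bounded solution of $\psi_*''-\frac14\psi_*+5V_*^4\psi_*=0$. Its Wronskian with $V_*'$ vanishes, so $\psi_*=cV_*'$. Subtracting the identities \eqref{eq:action} for the two profiles, we get
\[
\frac\beta\theta\cdot\frac{G(\tilde\beta)-G(\beta)}{\tilde\beta-\beta}=\int_0^\infty\coth s\;(V'+\tilde V')\psi'\,ds\ \longrightarrow\ 2c\int_\R V_*'V_*''\,ds=0 .
\]
The left-hand side tends to $2E_*$, a contradiction.
\end{proof}

\subsection{The universal profile}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $p\to5$ and $f\to f^0$ along a sequence with $f\in\pr\cG_p$. Conditions (i) and (ii) are invariant under the quintic scaling, so we may use the normalization of Section~\ref{sec:boost}. Let $T$, $u_k$ and $v=v_\infty$ be as in the proof of Theorem~\ref{thm:main}. Multiplying the stationary equation \eqref{eq:v} by $2\chi=2(1-x)v'+2mv$ and integrating gives
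\[
\theta E(v)=m^2v(0)^2-2\Phi(0,v(0)).
\]
By \eqref{eq:upper}, $E(v)\le M_0+o(1)$. As $|v(0)|\le2\delta_0$, it follows that $v(0)^2\les\theta$ and
\[
U(1)^2=2^{2m}v(0)^2=(8+o(1))\,\theta E(v).
\]
Lemma~\ref{lem:ode} therefore applies once we show $\limsup E(v)<2E_*$. In case (i) this follows from \eqref{eq:upper} and \eqref{eq:total}.

In case (ii), let $u^0$ be the quintic solution. Along the ray $t=t_1+r$, the integral
\begin{equation}\label{eq:flux}
4\pi\int_0^R\Big[\frac12(Lu^0)^2-\frac16(u^0)^6\Big]r^2\,dr
\end{equation}
equals the energy of $u^0$ in $\{r\le R\}$ at time $t_1+R$. By Huygens' principle the free wave is small in $\{r\le t-t_1\}$ when $t_1$ is large. So we can fix $t_1$ such that \eqref{eq:flux} is at most $5\pi E_*$ for all large $R$.

Since $u^0$ is global, $T\to\infty$ along our sequence. We compute $H_k(T,T-t_1)$ from \eqref{eq:ray}. By continuous dependence, the part $r\le R$ is at most $\frac54E_*+o(1)$. To bound the rest, we let constants depend on $u^0$ and $t_1$. In the strip $\{t-t_1\le r\le t+R_0,\ r\ge1\}$ we have $|\Lb w_k|\les1$. Indeed, outgoing rays enter the strip through a fixed compact set, and $|N|\les r^{-1-\alpha}$. Integrating across the strip and using \eqref{eq:far}, we get $|u_k|\les r^{-3/4}$ for $r\ge\max(1,t-t_1)$. By \eqref{eq:in}, $|Lw_k|\les r^{-3/4}$ there as well. The part $r\ge R$ of \eqref{eq:ray} is thus $O(R^{-1/2})$. By \eqref{eq:upper}, $\limsup E(v)\le\frac54E_*$.

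It remains to find threshold data near $(W,0)$. By case (i), this also proves that $U_p$ exists, and its other properties follow from Lemma~\ref{lem:ode}. We use the positivity of the fundamental solution in $\R^3$. Let $0<c<1$. The free wave with data $(cW,0)$ is nonnegative, because $rW$ is increasing. Also $(cW)^p\le cW^5=-\Delta(cW)$. Picard iteration gives $0\le u\le cW$, so $(cW,0)\in\cG_p$.

Now let $c>1$ and $f_1=(-\Delta)^{-1}(c\,\zeta(r/R)W^5)$, where $\zeta$ is a cut-off equal to one on $[0,1]$ and supported in $[0,2]$. As $R\to\infty$ we have $(f_1,0)\to(cW,0)$ in $X$, and $f_1\ge c(1-CR^{-2})W$ on $r\le2R$. So $\Delta f_1+f_1^p\ge0$ if $R$ is large and then $p$ is close to $5$. The derivative $u_t$ solves the linearized equation with data $(0,\Delta f_1+f_1^p)$, and is therefore nonnegative. Thus $u\ge f_1>0$, which is incompatible with \eqref{eq:decay}, and $(f_1,0)\notin\cG_p$. The segment joining these two data meets $\pr\cG_p$. It lies as close to $(W,0)$ as we wish.
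\end{proof}

\end{document}
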